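# Long-time tail and logarithmic density correction in the planar Lorentz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a point particle moving in the plane among fixed, Poisson distributed hard discs of radius $\varepsilon$, at the density for which the mean free path is one. According to the linear Boltzmann equation, its velocity autocorrelation function decays exponentially. We prove that for $\log(1/\varepsilon)\le t\le\varepsilon^{-\gamma}$, with some $\gamma>0$, it equals $-\varepsilon/(2\pi t^2)$ up to a relative error $O(1/t)$. This is the long-time tail predicted by Ernst and Weyland in 1971, with the predicted amplitude. On the same time scales we obtain the correction of order $\varepsilon\log(1/\varepsilon)$ to the Green–Kubo integral predicted by van Leeuwen and Weijland in 1967. The proof evaluates the contribution of a single recollision or interference and gives explicit estimates for all remaining non-Markovian events.

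## 1 Introduction

We consider the planar Lorentz gas, in which a particle of unit speed is reflected by fixed discs of radius $\varepsilon$. The centres form a Poisson process of density $n=1/(2\varepsilon)$. As $\varepsilon\to0$, the law of the particle converges to a solution of the linear Boltzmann equation
$$\partial_tf+v\cdot\nabla_xf=\frac14\int_0^{2\pi}\sin\frac\theta2\,\big(f(R_\theta v)-f(v)\big)\,d\theta, \tag{1.1}$$
where $R_\theta$ is the rotation by $\theta$. For (1.1) the velocity autocorrelation function is $e^{-4t/3}$ and the diffusion coefficient is $D_0=3/8$. We study how these quantities change at small positive density.

Kinetic theory predicts two qualitative changes. Transport coefficients have no power series in the density [DC], and time correlations decay algebraically [AW]. For the Lorentz gas, van Leeuwen and Weijland [LW] obtained
$$\frac D{D_0}=1-\frac43\,n\varepsilon^2\log\frac1{n\varepsilon^2}+O(n\varepsilon^2), \tag{1.2}$$
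and Ernst and Weyland [EW] obtained, to leading order in the density,
$$\mathbb E\,[V(0)\cdot V(t)]\simeq-\frac1{4\pi n\,t^2}. \tag{1.3}$$
Both formulas come from summing selected collision sequences, the ring events, without control of the others. They are supported by simulations [Br, HF]. We refer to [vB, De] for reviews.

The rigorous theory concerns the leading order. Equation (1.1) was derived in [G, S, BBS]. Explicit error bounds, valid on diverging time scales, are given in [BNPP] for the planar Lorentz g. For the Rayleigh gas they are given in [NWL]. Lutsko and Tóth [LT] proved an invariance principle in three dimensions for times $o(\varepsilon^{-2}|\log\varepsilon|^{-2})$; see also the survey [DL]. These works bound the probability of a non-Markovian event, which is much larger than the effect (1.3). Long-time tails have been proved for stochastic models of diffusion in a random medium [HNR]. To our knowledge, neither (1.2) nor (1.3) has been derived from the mechanical model in any regime.

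In this paper we prove both formulas, with their constants, for times between $\log(1/\varepsilon)$ and a negative power of $\varepsilon$. The lower end is natural, since the Boltzmann term dominates the tail up to time about $\frac34\log(1/\varepsilon)$. We do not treat the limit $t\to\infty$ at fixed $\varepsilon$ (cf. Section 6).

Our starting point is the method of Nota, Winter and Lods [NWL], which develops [G, BNPP]. There the non-Markovian events are sorted into recollisions and interferences, indexed by pairs of collisions. Each is estimated by freezing all collision variables but one, separately at long and at short distance, and the sum is controlled by the number of collisions of the limit process. We carry this scheme one order further. A single pathology is evaluated exactly to leading order (Section 5), and the estimates are applied to the occurrence of two pathologies (Section 4).

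The main difficulty is that one pathology can force another. In particular, a pair of nearby discs might send the particle back along its own path. If this happened with a probability that is not small, it would produce a correlation of order $\varepsilon$ with no decay in time. We exclude it using the dispersing property of the billiard [Si] and the invariance of the Liouville measure. The coupling of Section 3.1 is that of [LT], and the integral evaluated in Section 5.3 is the ring integral of [EW].

## 2 The model and main results

**Definition 2.1 (Lorentz gas).** Let $\varepsilon\in(0,1/2)$. The obstacles are the discs of radius $\varepsilon$ centred at the points of a Poisson process of intensity $1/(2\varepsilon)$ on $\{c\in\mathbb R^2:|c|>\varepsilon\}$. They may overlap. The particle starts at the origin with a fixed unit velocity $e$, moves freely, and is specularly reflected by the obstacles. We denote its position and velocity by $(X(t),V(t))$, with $V$ right-continuous.

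**Remark 2.2.** By the invariance of the Liouville measure, the motion is almost surely defined for all times (cf. [G, BBS]). If $e$ is chosen uniformly, then $V$ is a stationary process.

We are interested in the velocity autocorrelation function and its Green–Kubo integral,
$$C_\varepsilon(t)=\mathbb E\,[e\cdot V(t)],\qquad D_\varepsilon(t)=\frac12\int_0^tC_\varepsilon(s)\,ds=\frac14\frac d{dt}\,\mathbb E\,|X(t)|^2 .$$
Throughout, $C$ and the constants in $O(\cdot)$ do not depend on $\varepsilon$, on time, or on collision indices.

**Theorem 2.3 (Long-time tail).** *There is $\gamma>0$ such that, for all small $\varepsilon$ and $1\le t\le\varepsilon^{-\gamma}$,*
$$\Big|C_\varepsilon(t)-e^{-4t/3}+\frac{\varepsilon}{2\pi t^2}\Big|\le C\varepsilon\Big(t^{-3}+\log\frac1\varepsilon\;e^{-t/5}\Big). \tag{2.1}$$
*In particular,*
$$C_\varepsilon(t)=-\frac{\varepsilon}{2\pi t^2}\Big(1+O\Big(\frac1t\Big)\Big)\qquad\text{for }\ \log\frac1\varepsilon\le t\le\varepsilon^{-\gamma}. \tag{2.2}$$

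**Theorem 2.4 (Logarithmic correction).** *For all small $\varepsilon$ and $\log(1/\varepsilon)\le t\le\varepsilon^{-\gamma}$,*
$$D_\varepsilon(t)=\frac38\Big(1-\frac23\,\varepsilon\log\frac1\varepsilon\Big)+O(\varepsilon).$$

**Remark 2.5.** Since $n=1/(2\varepsilon)$, these are the formulas (1.3) and (1.2). We have not optimized $\gamma$.

## 3 From the particle system to the ring terms: expansion of the autocorrelation function

In Section 3.1 we construct the Lorentz process and the Markov process associated with (1.1) on one probability space. In Section 3.2 we state an expansion of $C_\varepsilon$ in terms of the pathologies of the Markov process and deduce the theorems from it.

### 3.1 The flight process and the coupling

For a unit vector $v$ and an impact parameter $\beta\in(-1,1)$, set
$$\nu(v,\beta)=\beta v^\perp-\sqrt{1-\beta^2}\,v,\qquad v^\beta=v-2\,\big(v\cdot\nu(v,\beta)\big)\,\nu(v,\beta).$$
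If $\beta$ is uniform, the angle from $v$ to $v^\beta$ has density $\kappa(\theta)=\frac14|\sin(\theta/2)|\le\frac14$. The Fourier coefficients of $\kappa$ are $-1/(4m^2-1)$, $m\in\mathbb Z$. In particular $\mathbb E\,v^\beta=-v/3$.

Let $(T_j,\beta_j)_{j\ge1}$ be a Poisson process on $(0,\infty)\times(-1,1)$ with intensity $\frac12\,ds\,d\beta$. We call its points *proposals*. A particle at $(x,v)$ at time $T_j$ is offered the disc with centre $x-\varepsilon\nu(v,\beta_j)$. If it accepts, its velocity becomes $v^{\beta_j}$.

**Definition 3.1 (Flight process).** The flight process $(Y,U)$ starts at $(0,e)$, accepts all proposals, and ignores the discs it has accepted before. With $T_0=0$ we write
$$y_j=Y(T_j),\qquad u_j=U(T_j),\qquad \ell_j=T_{j+1}-T_j,\qquad S_j=[y_j,y_{j+1}].$$
The $j$-th disc is $B_j$, with centre $c_j$. *Flight $j$* is the time interval $(T_j,T_{j+1}]$. The $\sigma$-field $\mathcal F_j$ is generated by the first $j$ proposals, and $\mathcal F_j^-$ by $\mathcal F_{j-1}$ and $\ell_{j-1}$.

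The lengths $\ell_j$ are independent standard exponential variables, independent of the directions. We put
$$g(t)=e^{-4t/3}.$$
Then $s\mapsto g(t-s)U(s)$ is a martingale on $[0,t]$, and $\mathbb E\,U(t)=g(t)e$.

**Lemma 3.2 (cf. [LT]).** *Consider the particle which is reflected by every disc it has accepted, and which rejects a proposal exactly when the proposed centre is at distance less than $\varepsilon$ from its past trajectory. Its law is that of $(X,V)$.*

*Proof.* Given the Lorentz trajectory up to time $s$, the centres not yet met form a Poisson process on the complement of the $\varepsilon$-neighbourhood of that trajectory. In time $ds$, the points $X(s)-\varepsilon\nu(V(s),\beta)$ sweep the area element $\varepsilon\,d\beta\,ds$. A new centre is therefore met with intensity $\frac12\,d\beta\,ds$ outside the neighbourhood, and with intensity zero inside it. ∎

From now on $(X,V)$ denotes this realization. The next lemma is the source of all cancellations.

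**Lemma 3.3.** *Let $R_m$ be the rotation taking $e$ to $u_m$. Suppose that $Z=R_mZ'$, where $Z'$ is an integrable random vector independent of $\beta_1,\dots,\beta_m$. Then*
$$\mathbb E\,[e\cdot Z]=(-1/3)^m\,\mathbb E\,[u_m\cdot Z].$$

*Proof.* Since $\kappa$ is even, $\mathbb E\,R_m=(-1/3)^mI$. Moreover $u_m\cdot Z=e\cdot Z'$. ∎

### 3.2 Strategy

The processes $X$ and $Y$ coincide until one of the following events occurs.

**Definition 3.4 (Pathologies).** Let $j\ge1$. Each pathology of flight $j$ has a time $s$ and a jump $\mathbf d$.

* **Recollision $(i,j)$**, $1\le i\le j-1$: $Y$ enters $B_i$ at a time $s$ in flight $j$. The jump is the change of velocity that a specular reflection would produce.
* **Interference $(i,j)$**, $0\le i\le j-1$: the centre $c_{j+1}$ is at distance less than $\varepsilon$ from $S_i$. Here $s=T_{j+1}$ and $\mathbf d=u_j-u_{j+1}$.

A pathology is *direct* if $i=j-1$ and *indirect* if $i\le j-2$.

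At the first pathology we have $V(s)-U(s)=\mathbf d$. We will see that an indirect pathology is typically isolated. A direct one may be followed by others, which we treat together with it.

**Definition 3.5 (Contributions of the pathologies).**

(i) Let $i\le j-2$, and let $Q_i=\{y_i+\sigma u_i+bu_i^\perp:0\le\sigma\le\ell_i,\ |b|<\varepsilon\}$. We set
$$Z_{ij}(t)=\sum\mathbf 1_{\{s\le t\}}\,g(t-s)\,\mathbf d .$$
The sum contains the recollision $(i,j)$ if it occurs, and the interference $(i,j)$ if $c_{j+1}\in Q_i$.

(ii) Let $j\ge1$. The *two-disc process*, with velocity $V^j$, starts from $(y_j,u_j)$ at time $T_j$. It is reflected by $B_j$ and, if $j\ge2$, by $B_{j-1}$. It rejects the proposals whose centre is at distance less than $\varepsilon$ from $S_{j-1}$. Let $\theta_j$ be the minimum of $T_j+\ell_{j-1}+1$ and the time of its first accepted proposal. Let $A_j$ be the event that the interference $(j-2,j-1)$ does not occur, with $A_1$ the sure event. We set
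$$Z_j(t)=\mathbf 1_{A_j}\mathbf 1_{\{T_j\le t\}}\;g(t-\theta_j\wedge t)\,(V^j-U)(\theta_j\wedge t).$$

The two-disc process is almost surely well defined, as in Remark 2.2. Direct pathologies occur before time $T_j+\ell_{j-1}+1$, and $Z_j(t)=0$ unless flight $j$ has one by time $t$. We separate short and long loops:
$$\mathcal S(t)=\sum_{j\ge1}\mathbb E\,[e\cdot Z_j(t)]+\sum_{2\le j-i\le15}\mathbb E\,[e\cdot Z_{ij}(t)],\qquad \mathcal R(t)=\sum_{j-i\ge16}\mathbb E\,[e\cdot Z_{ij}(t)].$$

**Proposition 3.6 (Expansion).** *There is $\gamma\in(0,1/3)$ such that, for small $\varepsilon$ and $0\le t\le\varepsilon^{-\gamma}$,*
$$C_\varepsilon(t)=g(t)+\mathcal S(t)+\mathcal R(t)+O(\varepsilon^{1+3\gamma}).$$

**Proposition 3.7 (Short loops).** *For all $t\ge0$ we have $|\mathcal S(t)|\le C\varepsilon\log(1/\varepsilon)\,e^{-t/5}$. Moreover,*
$$\int_0^\infty\mathcal S(t)\,dt=-\frac12\,\varepsilon\log\frac1\varepsilon+O(\varepsilon).$$

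**Proposition 3.8 (Long loops).** *There is a bounded function $\Phi$ on $[0,\infty)$, independent of $\varepsilon$, such that*
$$\mathcal R(t)=\frac{32}9\,\varepsilon\,(g*g*\Phi)(t)+O(\varepsilon^2),\qquad \Phi(r)=-\frac1{4\pi r^2}+O(r^{-3})\quad(r\ge1).$$
*Here $*$ is convolution on $[0,\infty)$.*

Proposition 3.6 is proved in Section 4, and the other two in Section 5.

*Proof of Theorems 2.3 and 2.4.* The function $(g*g)(s)=s\,g(s)$ decays exponentially and has integral $9/16$. Hence
$$\mathcal R(t)=-\frac{\varepsilon}{2\pi t^2}+O(\varepsilon t^{-3}+\varepsilon^2),\qquad t\ge1.$$
For $t\le\varepsilon^{-\gamma}$ we have $\varepsilon^2\le\varepsilon^{1+3\gamma}\le\varepsilon t^{-3}$, and (2.1) follows. If $t\ge\log(1/\varepsilon)$, then $e^{-4t/3}\le\varepsilon e^{-t/3}$ and $\log(1/\varepsilon)e^{-t/5}\le Ct^{-3}$. This gives (2.2).

For Theorem 2.4 we integrate the expansion over $[0,t]$. The term $g$ gives $\frac34+O(\varepsilon)$, and $\mathcal S$ gives $-\frac12\varepsilon\log(1/\varepsilon)+O(\varepsilon)$. Since $\Phi$ is integrable, $\mathcal R$ and the error term give $O(\varepsilon)$. ∎

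## 4 Explicit control of multiple pathologies: proof of Proposition 3.6

Let $N=\varepsilon^{-\gamma}$ and $t\le N$. In this section $A\lesssim B$ means $A\le CN^{C_0}B$, with an exponent $C_0$ that does not depend on $\gamma$. We will choose $\gamma$ at the end.

The probability of more than $6N$ proposals in $[0,2N]$ is at most $e^{-N}$. The sum of all the $|Z_j(t)|$ and $|Z_{ij}(t)|$ is bounded by a constant times the square of the number of proposals in $[0,t]$. We may therefore restrict all indices to be at most $6N$. Sums over indices and factors $\log(1/\varepsilon)$ are then absorbed in $\lesssim$. We fix
$$a=\tfrac1{100},\qquad\eta=\varepsilon^{1-a},\qquad\lambda=\varepsilon^{1/4},\qquad K=\varepsilon^{-3a}.$$
Two directions are called *$\lambda$-parallel* if the sine of their angle is at most $\lambda$ in absolute value.

**Definition 4.1 (Rays and incidents).** *Ray $j$* is the segment $\{y_j+su_j:0\le s\le N\}$. A proposal at time $T_j+s$ is placed on it at the point $y_j+su_j$. An *incident* of ray $j$ is one of the following:

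* an index $1\le i\le j-1$ such that the ray meets $B_i$;
* a pair consisting of a proposal on the ray and an index $0\le i\le j-1$, such that the proposal is placed within $2\varepsilon$ of $S_i$.

The incident is direct if $i=j-1$ and indirect otherwise.

Every pathology of flight $j$ up to time $t$ gives an incident of ray $j$. Incidents also describe what $X$ meets after rejecting a proposal.

**Lemma 4.2 (Two incidents on one ray).** *The probability that ray $j$ has two incidents, at least one of them indirect, is $\lesssim\varepsilon\lambda^{1/2}$.*

Next we describe the motion after a recollision. Let $H_j$ be the event that the flights before flight $j$ have no pathology and that ray $j$ meets one of $B_1,\dots,B_{j-1}$. On $H_j$, let $B_i$ be the first disc met, and consider the billiard orbit issued from $(y_j,u_j)$ among $B_1,\dots,B_j$. We call this orbit *clean* in either of two cases.

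1. $|y_j-y_i|>\eta$, there is exactly one reflection, and the final direction is not $\lambda$-parallel to any of $u_0,\dots,u_j$.
2. $i=j-1$ and $\ell_{j-1}\le\eta$, there are at most $K$ reflections, all on $B_{j-1}$ and $B_j$, and the final direction is not $\lambda$-parallel to any of $u_0,\dots,u_{j-2}$.

**Lemma 4.3 (Exit after a recollision).** *The probability that $H_j$ occurs and the orbit is not clean is $\lesssim\varepsilon^{1+a}$.*

**Lemma 4.4 (Two pathologies of the flight process).** *Let $\mathcal B$ be the event that, up to time $t$, one of the following occurs:*

*(a) one flight has two pathologies, at least one of them indirect;*

*(b) there is a pair of pathologies in different flights which is not an interference $(j-1,j)$ followed by a direct pathology of flight $j+1$;*

*(c) $|y_{j+1}-y_m|\le2\varepsilon$ for some $m\le j-1$.*

*Then $\mathbb P(\mathcal B)\lesssim\varepsilon^{1+a}$.*

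We first collect the estimates on which all three lemmas rest.

### 4.1 Estimates for a single flight

Let $\varepsilon\le r\le1$, let $z$ be a point and $L$ a line. We use three elementary facts about a straight path $x(s)$ of unit speed.

* **(E1)** The path spends time at most $2r$ within distance $r$ of $z$. The integral of $\min(1,r/|x(s)-z|)$ over a piece of length $N$, or against $e^{-s}ds$, is $\lesssim r$.
* **(E2)** If its direction has density at most $\frac14$, the path comes within distance $r$ of $z$ with probability at most $C\min(1,r/|x(0)-z|)$.
* **(E3)** If the path makes the angle $\varphi$ with $L$, it spends time at most $2r/|\sin\varphi|$ within distance $r$ of $L$. If its direction has density at most $\frac14$, the minimum of this time and $N$ has mean $\lesssim r$.

Given $\mathcal F_j^-$, the direction $u_j$ has density at most $\frac14$, and proposals have rate one. So for $\mathcal F_{j-1}$-measurable $z$,
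$$\mathbb P(\text{ray $j$ comes within $r$ of $z$}\mid\mathcal F_{j-1})\lesssim r, \tag{4.1}$$
$$\mathbb P(|y_j-z|\le r\mid\mathcal F_{j-1})\le2r,\qquad\mathbb P(|y_{j+1}-z|\le r\mid\mathcal F_{j-1})\lesssim r^2. \tag{4.2}$$
For $\mathcal F_j^-$-measurable $L$,
$$\mathbb P(y_{j+1}\text{ or a proposal on ray $j$ lies within $r$ of $L$}\mid\mathcal F_j^-)\lesssim r. \tag{4.3}$$
In particular,
$$\mathbb P(\text{ray $j$ has an incident}\mid\mathcal F_{j-1})\lesssim\varepsilon. \tag{4.4}$$

### 4.2 Proof of Lemma 4.2

Let $\mathcal A$ be the set of directions that are $\lambda$-parallel to one of $u_0,\dots,u_{j-1}$. Then $\mathbb P(u_j\in\mathcal A\mid\mathcal F_j^-)\lesssim\lambda$.

*Step 1: the probability that $u_j\in\mathcal A$ and there is an indirect incident is $\lesssim\varepsilon\lambda^{1/2}$.*

Consider first a proposal within $2\varepsilon$ of $S_i$, $i\le j-2$. The event $|\sin\angle(u_{j-1},u_i)|\le\lambda^{1/2}$ has probability $\lesssim\lambda^{1/2}$, and on it we use (4.3). Off this event we freeze all directions, the lengths $\ell_0,\dots,\ell_{j-2}$, and the positions of the proposals along the ray. Varying $\ell_{j-1}$ moves the ray across the line of $S_i$ with speed at least $\lambda^{1/2}$. Each proposal thus gives an incident with conditional probability at most $4\varepsilon\lambda^{-1/2}$. The condition $u_j\in\mathcal A$ depends only on the directions and contributes a factor $\lambda$.

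Now suppose that the ray meets $B_i$, $i\le j-2$. The event $|\sin\angle(u_{j-1},u_{j-2})|\le\lambda^{1/2}$ has probability $\lesssim\lambda^{1/2}$, and on it we use (4.1). Off this event, $|\sin\angle(u_j,u_k)|\ge\lambda^{1/2}/2$ for $k=j-1$ or $k=j-2$. Varying $\ell_k$ moves the ray and leaves $B_i$ fixed. The conditional probability is again at most $4\varepsilon\lambda^{-1/2}$, and we conclude as before.

*Step 2: the case $u_j\notin\mathcal A$.* By (E3), the ray spends time $\lesssim\varepsilon/\lambda$ within $2\varepsilon$ of $S_0\cup\dots\cup S_{j-1}$. Given $\mathcal F_j$, one proposal falls there with probability $\lesssim\varepsilon/\lambda$, and two with probability $\lesssim(\varepsilon/\lambda)^2$. The event that the ray meets a disc is $\mathcal F_j$-measurable and has probability $\lesssim\varepsilon$. This settles all pairs of incidents except the two kinds treated next.

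*Step 3: the ray meets $B_i$ and $B_k$, $i<k\le j-1$.* The case $|y_i-y_k|\le\lambda$ contributes $\lesssim\lambda\varepsilon$, by (4.2) and (4.1). Otherwise let $L$ be the line through $y_i$ and $y_k$, which is $\mathcal F_{j-1}^-$-measurable. The ray passes within $2\varepsilon$ of both points. Hence $y_j$ is within $CN\varepsilon/\lambda$ of $L$, and $u_j$ is within an angle $C\varepsilon/\lambda$ of a direction of $L$. By (4.3) for flight $j-1$ and the density bound for $u_j$, this has probability $\lesssim(\varepsilon/\lambda)^2$.

*Step 4: one proposal is within $2\varepsilon$ of $S_i$ and $S_k$, $i<k\le j-1$.* The case where $u_i$ and $u_k$ are $\lambda$-parallel contributes $\lesssim\lambda\varepsilon$, by (4.3). Otherwise the proposal is within $C\varepsilon/\lambda$ of the intersection of the two lines, which is $\mathcal F_{j-1}$-measurable. By (4.1) and (E1), this has probability $\lesssim(\varepsilon/\lambda)^2$. ∎

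### 4.3 Proof of Lemma 4.3

**Long distance.** Suppose $|y_j-y_i|>\eta$. Condition on $\mathcal F_j^-$ and put $r=|y_j-c_i|$. Parametrize the directions $u_j$ that meet $B_i$ by the signed distance $b\in(-\varepsilon,\varepsilon)$ between the ray and $c_i$. The density of $b$ is at most $C/r$. Measured from $c_i-y_j$, the angle of the reflected direction is
$$\pi+\arcsin(b/r)-2\arcsin(b/\varepsilon).$$
When $r\ge2\varepsilon$, this function is monotone, its derivative is at least $1/\varepsilon$ in modulus, and its range has length at most $2\pi$. So for every $\mathcal F_j^-$-measurable set $\mathcal D$ of directions,
$$\mathbb P(\text{the ray meets $B_i$ and is reflected into }\mathcal D\mid\mathcal F_j^-)\le C\,\frac\varepsilon r\,|\mathcal D|. \tag{4.5}$$

The event that the ray meets $B_i$ and $|y_k-y_i|\le\eta$ for some other $k\le j-1$ has probability $\lesssim\eta\varepsilon$, by (4.2) and (4.1). Off this event, the reflected ray can meet a disc $B_k$, $k\le j$, only if its direction is within $C\varepsilon/\eta$ of that of $y_k-y_i$. Also, $u_j$ is within $C\varepsilon/\eta$ of the direction of $y_i-y_j$. The orbit is therefore clean unless it is reflected into an $\mathcal F_j^-$-measurable set of measure $\lesssim\varepsilon/\eta+\lambda\lesssim\varepsilon^a$. By (4.5) and (E1), this has probability $\lesssim\varepsilon^{1+a}$.

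**Short distance, $i\le j-2$.** By (4.2), $\mathbb P(|y_j-y_i|\le\eta)\lesssim\eta^2$.

**Short distance, $i=j-1$.** Now $\ell_{j-1}\le\eta$. We may assume $|y_k-y_{j-1}|>\lambda$ for all $k\le j-2$, since the contrary has probability $\lesssim\lambda\eta$. The other discs are then far from the pair $B_{j-1},B_j$. On $H_j$ there is no interference $(j-2,j-1)$. Thus $S_{j-2}$, extended backwards, is part of an orbit of the two-disc billiard which comes from infinity and hits $B_{j-1}$ and then $B_j$. Let $m$ be the total number of reflections of this orbit.

Condition on $\mathcal F_{j-1}^-$, and use the variables
$$b=\varepsilon\beta_{j-1},\qquad z=c_j-c_{j-1},\qquad|z|\le2\eta .$$
For fixed $b$, the map $(\ell_{j-1},\beta_j)\mapsto z$ is injective with Jacobian $\varepsilon$. So $(b,z)$ has density at most $(2\varepsilon)^{-2}$.

*Number of reflections.* For fixed $|z|$, integrating over $b$ and the polar angle $\varphi$ of $z$ amounts to fixing the two discs and integrating over incoming lines. The billiard flow carries the measure $db\,d\varphi$ to the Liouville measure on collision states. Each collision state lies on at most one incoming orbit, and the total measure of the collision states is at most $8\pi\varepsilon$. Hence $\int m\,db\,d\varphi\le8\pi\varepsilon$, and the probability of $m>K$ is at most
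$$(2\varepsilon)^{-2}\int_0^{2\eta}r\,dr\;\frac{8\pi\varepsilon}K\le C\varepsilon^{1+a}. \tag{4.6}$$

*Final direction.* Fix $z$ and $m\le K$. The two discs are hit alternately, so $m$ determines the sequence of discs. Consider two such orbits with the same incoming direction $w_0$. For the first, let $x_p$ be the collision points, $\nu_p$ the outer normals and $w_p$ the outgoing directions, $1\le p\le m$. Then
$$w_p-w_{p-1}=J_p\nu_p\quad\text{with }J_p\ge0,\qquad x_{p+1}-x_p=L_pw_p\quad\text{with }L_p\ge0.$$
Use primes for the second orbit and $\Delta$ for differences. Since $\Delta x_p=\varepsilon\Delta\nu_p$,
$$\Delta x_p\cdot(\Delta w_p-\Delta w_{p-1})=\frac{J_p+J_p'}{2\varepsilon}\,|\Delta x_p|^2,\qquad(\Delta x_{p+1}-\Delta x_p)\cdot\Delta w_p=\frac{L_p+L_p'}2\,|\Delta w_p|^2 .$$
We sum these identities and use $\Delta w_0=0$, $|\Delta x_m|\le2\varepsilon$ and $|\Delta b|\le|\Delta x_1|$. This gives
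$$(J_1+J_1')\,|\Delta b|^2\le4\varepsilon^2\,|\Delta w_m|. \tag{4.7}$$
Here $J_1=2\sqrt{1-b^2/\varepsilon^2}$, so the values of $b$ with $J_1<\lambda^{1/3}$ have measure at most $C\varepsilon\lambda^{2/3}$. By (4.7), the other values for which $w_m$ lies in a given arc of length $C\lambda$ form a set of diameter at most $C\varepsilon\lambda^{1/3}$.

After leaving the pair, the orbit can meet $B_k$, $k\le j-2$, only if $w_m$ is within $C\eta/\lambda\le\lambda$ of the direction of $y_k-y_{j-1}$. It is therefore clean unless $w_m$ belongs to one of at most $CN$ arcs of length $C\lambda$, all determined by $\mathcal F_{j-1}^-$. Summing over $m\le K$ and integrating in $z$, we bound the probability of this event by
$$\lesssim\varepsilon^{-2}\,\eta^2\,K\,\varepsilon\lambda^{1/3}=\varepsilon^{1+\frac1{12}-5a}\le\varepsilon^{1+a}.$$
Together with (4.6), this proves the lemma. ∎

### 4.4 Proof of Lemma 4.4

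Case (a) follows from Lemma 4.2, and case (c) from (4.2). For (b), consider pathologies in flights $j<j'$. If $j'\ge j+2$, two applications of (4.4) give a probability $\lesssim\varepsilon^2$. The same holds if $j'=j+1$ and the first pathology is a recollision, because the event that ray $j$ meets a disc is $\mathcal F_j$-measurable.

It remains to treat an interference $(i,j)$ followed by a pathology of flight $j+1$. The interference implies that $y_{j+1}$ is within $2\varepsilon$ of $S_i$. This event is $\mathcal F_{j+1}^-$-measurable and has probability $\lesssim\varepsilon$. Given $\mathcal F_{j+1}^-$, an interference in flight $j+1$ has probability $\lesssim\varepsilon$. A recollision $(k,j+1)$ has probability at most $C\varepsilon/\eta=C\varepsilon^a$, unless $|y_{j+1}-y_k|\le\eta$.

For $k\le j-1$, this last event has probability $\lesssim\eta^2$ by (4.2). For $k=j$ and $i\le j-2$, it implies that $\ell_j\le\eta$ and that $y_j$ is within $2\eta$ of $S_i$. This has probability $\lesssim\eta^2$ by (4.3). The case $k=j$, $i=j-1$ is the one excluded in (b). ∎

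### 4.5 Proof of Proposition 3.6

Let $\tau$ be the time of the first pathology of $Y$, and let $j$ be the index of its flight. By (4.4), $\mathbb P(\tau\le t)\lesssim\varepsilon$. We define an auxiliary process $(\hat X,\hat V)$, which equals $(Y,U)$ before $\tau$.

* If a direct pathology occurs at time $\tau$, it follows the two-disc process $V^j$ up to $\theta:=\theta_j$.
* Otherwise we set $\theta:=\tau$ and $\hat V(\tau)=V(\tau)$.

After the stopping time $\theta$, it evolves as a flight process with the same proposals.

*Step 1: comparison of $\hat X$ with $Y$.* By the martingale property of the flight process,
$$\mathbb E\,[\hat V(t)-U(t)]=\mathbb E\big[\mathbf 1_{\{\tau\le t\}}\,g(t-\theta\wedge t)\,(\hat V-U)(\theta\wedge t)\big].$$
Off the event $\mathcal B$, the variable on the right equals the sum of all $Z_{j'}(t)$ and $Z_{ij'}(t)$. Indeed, only the flight containing $\tau$ contributes: in the exceptional case of Lemma 4.4(b), $A_{j+1}$ fails and $Z_{j+1}=0$. Moreover, when (c) does not occur, an indirect interference $(i,j)$ implies $c_{j+1}\in Q_i$. Lemma 4.4 now gives
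$$\big|\mathbb E\,[e\cdot\hat V(t)]-g(t)-\mathcal S(t)-\mathcal R(t)\big|\lesssim\varepsilon^{1+a}. \tag{4.8}$$

*Step 2: comparison of $X$ with $\hat X$ up to the next accepted proposal.* We discard the events of Lemmas 4.2 and 4.3. Let $\theta'$ be the first time after $\tau$ at which $X$ accepts a proposal. Between $T_j$ and $\theta'$, the particle $X$ follows the billiard orbit issued from $(y_j,u_j)$. This orbit is either straight or clean.

On its first straight piece, $X$ and $\hat X$ agree. Indeed, if the first pathology is indirect, it is the only incident of ray $j$. If it is direct, all incidents of ray $j$ are direct, and the two-disc process takes them into account.

Suppose that the orbit has reflections, so that $H_j$ occurs. We bound the time it spends, after the first reflection, within $2\varepsilon$ of earlier straight pieces of the trajectory.

* In case 1, this time is $\lesssim\varepsilon/\lambda$ by (E3).
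* In case 2, the orbit spends time at most $CK\eta$ within $5\eta$ of $y_{j-1}$. Afterwards it spends time $\lesssim\varepsilon/\lambda$ near $S_0,\dots,S_{j-2}$.

Since $\mathbb P(H_j)\lesssim\varepsilon$, the probability that a proposal falls in these times is $\lesssim\varepsilon(\varepsilon/\lambda+K\eta)\lesssim\varepsilon^{1+a}$. If none does, no proposal is rejected after the first reflection. In the direct case, all reflections take place before $T_j+\ell_{j-1}+1$ and involve only $B_{j-1}$ and $B_j$. Hence $X=\hat X$ up to $\theta'\wedge t$.

*Step 3: comparison after $\theta'$.* The two processes can now separate only if $\hat X$ meets a known disc, or is offered a centre within $\varepsilon$ of its past. Condition on the proposals up to time $\tau$. They determine the orbit of Step 2, which has at most $K+1$ straight pieces.

Take a union bound over all later proposals on this orbit, treating each as if it were the accepted one. Its impact parameter is then uniform. By (E1)–(E3), the flight that follows has a pathology with total probability $\lesssim K\varepsilon$. The same bound holds for each later flight, as in (4.4). Since $\mathbb P(\tau\le t)\lesssim\varepsilon$, this step costs $\lesssim K\varepsilon^2$.

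We have shown that $\mathbb P(V(t)\ne\hat V(t))\lesssim\varepsilon^{1+a}$. By (4.8), the error in Proposition 3.6 is at most $CN^{C_0}\varepsilon^{1+a}$. The choice $\gamma=a/(C_0+3)$ completes the proof. ∎

## 5 Evaluation of the single pathologies: proofs of Propositions 3.7 and 3.8

### 5.1 Exponential decay of the short loops

Lemma 3.3 applies to $Z_j(t)$ with $m=(j-2)_+$, and to $Z_{ij}(t)$ with $m=(i-1)_+$. Since $g(r)\le e^{-r/5}$ for $r\ge0$,
$$|\mathbb E\,[e\cdot Z_{ij}(t)]|\le C\,3^{-i}e^{-t/5}\,\mathbb E\big[e^{T_{j+1}/5};\ \text{recollision $(i,j)$ or }c_{j+1}\in Q_i\big], \tag{5.1}$$
$$|\mathbb E\,[e\cdot Z_j(t)]|\le C\,3^{-j}e^{-t/5}\,\mathbb E\big[e^{(T_j+\ell_{j-1})/5};\ \text{flight $j$ has a direct pathology}\big]. \tag{5.2}$$

**Indirect pathologies.** The expectation in (5.1) equals $(5/4)^{j+1}$ times the probability of the same event when $\ell_0,\dots,\ell_j$ have rate $4/5$. We show that this probability is $O(\varepsilon)$.

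Let $\ell,\ell'$ be independent exponential variables of rate $4/5$, and let $u,u'$ be directions making the angle $\varphi$. Integrating first in $\ell'$ and then in $\ell$, we find
$$\sup_z\mathbb E\,|z+\ell u+\ell'u'|^{-1}\le C\big(1+\big|\log|\sin\varphi|\big|\big). \tag{5.3}$$
The right side is integrable against $\kappa$. By (E2), the recollision has probability at most $C\varepsilon\,\mathbb E\,|y_j-c_i|^{-1}$. This is $O(\varepsilon)$ by (5.3), applied to flights $j-2$ and $j-1$.

For fixed $\beta_{j+1}=\beta$, the vector $c_{j+1}-y_j$ has angular density at most $\frac14$. Its length $\varrho\ge\varepsilon$ satisfies $d\ell_j/d\varrho\le(1-\beta^2)^{-1/2}$. Averaging in $\beta$, we see that given $\mathcal F_j^-$ the density of $c_{j+1}$ at $z$ is at most $C/|z-y_j|$. Thus
$$\mathbb P(c_{j+1}\in Q_i)\le C\int_{-\varepsilon}^\varepsilon db\int_0^\infty d\sigma\;\mathbb E\big[\,|y_j-y_i-\sigma u_i-bu_i^\perp|^{-1};\ \ell_i\ge\sigma\big].$$
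Given $\ell_i\ge\sigma$, the length $\ell_i-\sigma$ is again exponential, and (5.3) bounds this by $C\varepsilon$. Since $\frac13\cdot\frac54<1$,
$$\sum_{2\le j-i\le15}|\mathbb E\,[e\cdot Z_{ij}(t)]|\le C\varepsilon\,e^{-t/5}. \tag{5.4}$$

**Direct pathologies.** Let $\alpha\in[-\pi,\pi]$ be the angle between $u_j$ and $-u_{j-1}$, and set $h=2\pi\varepsilon/|\alpha|$. After time $h$, the half-line from $y_j$ in the direction $u_j$ is farther than $2\varepsilon$ from $S_{j-1}$. A direct interference therefore requires $\ell_j\le h$, and a direct recollision requires $\ell_{j-1}\le2h$. Using also (E2), we obtain
$$\mathbb P(\text{flight $j$ has a direct pathology}\mid\mathcal F_j^-)\le C\min(1,\varepsilon/\ell_{j-1})+C\varepsilon\log(1/\varepsilon). \tag{5.5}$$
The expectation in (5.2) is thus at most $C(5/4)^j\varepsilon\log(1/\varepsilon)$. Together with (5.4), this proves the first statement of Proposition 3.7.

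### 5.2 The logarithm

By (5.4), the indirect terms contribute $O(\varepsilon)$ to $\int_0^\infty\mathcal S$. For the direct terms we write
$$I_j:=\int_0^\infty Z_j(t)\,dt=\mathbf 1_{A_j}\Big[\int_{T_j}^{\theta_j}(V^j-U)\,ds+\frac34\,(V^j-U)(\theta_j)\Big].$$
We have $|I_j|\le C(1+\ell_{j-1})$. Let $\mathbf d_j$ be the jump of the first direct pathology of flight $j$, with $\mathbf d_j=0$ if there is none.

*Step 1: reduction to the first jump.* Let $D_j$ be the event that, before $\theta_j$, the two-disc process has at least two reflections or rejections in total. Off $D_j$, it evolves as a flight process from the first pathology up to $\theta_j$. For a flight process with velocity $W$, the expression $\int^sW+\frac34W(s)$ is a martingale. Optional stopping gives, with $m=(j-2)_+$,
$$\mathbb E\,[u_m\cdot I_j]=\frac34\,\mathbb E\,[u_m\cdot\mathbf d_j]+O\Big(\mathbb E\big[1+\ell_{j-1};\ D_j\cup(A_j^c\cap\{\text{direct pathology}\})\big]\Big). \tag{5.6}$$
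We claim that the error is $O(\varepsilon)$. On $D_j$ there are two possibilities.

* There are two reflections. By (4.5), given $\ell_{j-1}=\ell$, this has probability at most $C\min(1,\varepsilon/\ell)^2$.
* There are two rejections, or one rejection and one reflection. Then either two proposals occur within time $5h$ after $T_j$, or one does and $\ell_{j-1}\le2h$. Given $\alpha$, this contributes at most $C\min(1,h)^2$.

The integrals of these bounds in $\ell$ and in $\alpha$, respectively, are $O(\varepsilon)$. Next, given $\ell_{j-1}=\ell$, the event $A_j^c$ forces $u_{j-1}$ to be within $C\varepsilon/\ell$ of $-u_{j-2}$. It thus has probability at most $C\min(1,\varepsilon/\ell)$. Multiplying by (5.5) and integrating in $\ell$ gives $O(\varepsilon)$ again. This proves the claim.

The second bound above also shows that flight $j$ has both a direct recollision and a direct interference with probability $O(\varepsilon)$. We may therefore compute their mean jumps separately.

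*Step 2: the recollision, $j\ge2$.* Condition on $\mathcal F_{j-1}$ and on $\ell=\ell_{j-1}$. The ranges $\ell\le C\varepsilon$ and $\ell\ge1$ contribute $O(\varepsilon)$. In between, the directions meeting $B_{j-1}$ satisfy $|\alpha|\le C\varepsilon/\ell$, and the density of $\alpha$ there is $\frac14+O(\varepsilon/\ell)$.

The offset $b$ therefore has density $(1+O(\varepsilon/\ell))/(4\ell)$ on $(-\varepsilon,\varepsilon)$. The flight reaches the disc with probability $1-O(\ell)$. For uniform $b$, the mean jump is $\frac43u_{j-1}+O(\varepsilon/\ell)$. The contribution is
$$\int_{C\varepsilon}^1\frac{2\varepsilon}{4\ell}\Big(\frac43u_{j-1}+O\Big(\frac\varepsilon\ell+\ell\Big)\Big)d\ell=\frac23\,\varepsilon\log\frac1\varepsilon\;u_{j-1}+O(\varepsilon).$$

*Step 3: the interference, $j\ge1$.* Condition on $\mathcal F_{j-1}$, on $s=\ell_j$ and on $\beta_{j+1}$. Again only $C\varepsilon\le s\le1$ matters. With probability $1-O(s)$ we have $\ell_{j-1}\ge2s$.

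In that case the interference occurs exactly when $\alpha$ lies in an interval of length $(2\varepsilon/s)(1+O(\varepsilon/s))$, contained in $\{|\alpha|\le C\varepsilon/s\}$. The mean of $u_j-u_{j+1}$ over $\beta_{j+1}$ is $-\frac43u_{j-1}+O(\varepsilon/s)$. The contribution is
$$-\frac23\,\varepsilon\log\frac1\varepsilon\;u_{j-1}+O(\varepsilon).$$

For $j\ge2$ the logarithms of Steps 2 and 3 cancel, while for $j=1$ there is no recollision. By (5.6) and Lemma 3.3,
$$\sum_{j\ge1}\mathbb E\,[e\cdot I_j]=-\frac34\cdot\frac23\,\varepsilon\log\frac1\varepsilon+O\Big(\varepsilon\sum_{j\ge1}3^{-j}\Big).$$
This completes the proof of Proposition 3.7. ∎

### 5.3 The long loops: proof of Proposition 3.8

We work in $L^2(\mathbb S^1,du/2\pi)$, with the bilinear pairing $\langle f,h\rangle=\int f\cdot h\,du/2\pi$. Operators act componentwise on vector-valued functions. Let $\mathcal K$ be convolution with $\kappa$, and for $k\in\mathbb R^2$ let
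$$\big(P_k(r)h\big)(u)=\mathbb E\big[e^{-ik\cdot Y(r)}h(U(r))\,\big|\,U(0)=u\big],\qquad P_k(r)=e^{r(\mathcal K-1-ik\cdot u)}.$$
These operators are contractions. Let $P_k^\sharp(r)$ be the same expectation restricted to paths with at least $16$ collisions in $(0,r)$.

**Lemma 5.1.** *We have $\|P_k^\sharp(r)\|\le C(1+|k|)^{-4}$. For every $k_0>0$ there are $c,C>0$ such that $\|P_k^\sharp(r)\|\le C(1+|k|)^{-4}e^{-cr}$ for $|k|\ge k_0$.*

*Proof.* Let $E_s$ be multiplication by $e^{-isk\cdot u}$. Decomposing at the first $16$ collisions,
$$P_k^\sharp(r)=\int_{s_0+\dots+s_{15}\le r}e^{-\sum s_p}\,E_{s_0}\mathcal KE_{s_1}\mathcal K\cdots E_{s_{15}}\mathcal K\;P_k\Big(r-\sum s_p\Big)\,ds. \tag{5.7}$$
The kernel of $\mathcal KE_s\mathcal K$ is an oscillatory integral over the circle with Lipschitz amplitude and nondegenerate stationary points. Van der Corput's lemma gives $\|\mathcal KE_s\mathcal K\|\le C(1+s|k|)^{-1/2}$. We apply this for $s_1,s_3,\dots,s_{15}$. Each of the eight integrations yields a factor $C(1+|k|)^{-1/2}$, which proves the first bound.

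The operator $\mathcal K$ is compact, and $\|\mathcal Kh\|=\|h\|$ only for constant $h$. Hence $\|\mathcal KE_s\mathcal K\|<1$ when $sk\ne0$. By continuity and the decay just proved, this holds uniformly for $s|k|\ge k_0/2$. In the expansion of $P_k(1)$ by the number of collisions, the term with $p$ collisions has norm at most $e^{-1}/p!$. For $p=2$ the bound is strict, uniformly in $|k|\ge k_0$. So $\|P_k(r)\|\le Ce^{-cr}$, where we may take $c\le\frac12$. Inserting this in (5.7) gives the second bound. ∎

By Lemma 5.1, on paths with at least $16$ collisions the position has a continuous density, given by Fourier inversion. We now express $\mathcal R$ through this density.

*Recollisions.* Collisions occur at rate one. Consider one at time $\sigma$, with incoming velocity $u_-$, outgoing velocity $u_+$ and normal $\nu$. Suppose that the particle returns to the same disc at time $\sigma+r$, with velocity $w$ and impact parameter $\beta$. Its displacement is then $\varepsilon\nu(w,\beta)-\varepsilon\nu$, and the jump is $w^\beta-w$. The expected number of such returns is the density at this displacement times the flux element $\varepsilon\,d\beta\,dr$.

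*Interferences.* We parametrize the rectangles $Q_i$ by $Y(\sigma)+bU(\sigma)^\perp$, with area element $d\sigma\,db$, $|b|<\varepsilon$. A proposal at time $\sigma+r$ has this point as its centre when the displacement is $bU(\sigma)^\perp+\varepsilon\nu(w,\beta)$. Proposals have intensity $\frac12d\beta\,dr$, and the jump is $-(w^\beta-w)$.

In both cases $j-i$ is the number of collisions in $(\sigma,\sigma+r)$. As in Lemma 3.3, averaging over the process before time $\sigma$ replaces $e$ by $g(\sigma)U(\sigma-)$. By rotation invariance we may then take $U(\sigma-)$ uniform. We obtain $\mathcal R=g*M*g$, where
$$M(r)=\frac{2\varepsilon}{(2\pi)^2}\int_{\mathbb R^2}\langle f_k,P_k^\sharp(r)h_k\rangle\,dk,$$
$$h_k(w)=\frac12\int_{-1}^1e^{i\varepsilon k\cdot\nu(w,\beta)}(w^\beta-w)\,d\beta,$$
$$f_k(u)=\mathbb E\big[e^{-i\varepsilon k\cdot\nu}\,u_-\,\big|\,u_+=u\big]-\frac u{2\varepsilon}\int_{-\varepsilon}^\varepsilon e^{ibk\cdot u^\perp}db .$$
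We have $f_0(u)=h_0(u)=-\frac43u$ and $|f_k-f_0|+|h_k-h_0|\le C\varepsilon|k|$. Since $|k|(1+|k|)^{-4}$ is integrable on $\mathbb R^2$,
$$M(r)=\frac{32}9\,\varepsilon\,\Phi(r)+O(\varepsilon^2),\qquad\Phi(r):=\frac1{(2\pi)^2}\int_{\mathbb R^2}\langle u,P_k^\sharp(r)u\rangle\,dk .$$
The function $\Phi$ is bounded. It remains to find its asymptotics.

The operator $\mathcal K-1$ is self-adjoint. It has the simple eigenvalue $0$, and the rest of its spectrum lies in $[-\frac43,-1]$. By analytic perturbation theory [K, Ch. VII], there is $k_0>0$ such that for $|k|\le k_0$
$$P_k(r)=e^{r\mu(k)}\,\frac{\phi_k\,\langle\phi_k,\cdot\rangle}{\langle\phi_k,\phi_k\rangle}+O(e^{-r/2}).$$
Here $\mu(k)$ and $\phi_k$ are the perturbed eigenvalue and eigenfunction, and we used that the generator is symmetric for $\langle\cdot,\cdot\rangle$. From $(\mathcal K-1)u=-\frac43u$ we find
$$\phi_k(u)=1-\frac34\,ik\cdot u+O(|k|^2),\qquad\mu(k)=-\frac38|k|^2+O(|k|^4).$$
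Both $\mu(k)$ and the following quantity are even in $k$, by rotation invariance:
$$\frac{\big(\int u\,\phi_k\,\frac{du}{2\pi}\big)\cdot\big(\int u\,\phi_k\,\frac{du}{2\pi}\big)}{\langle\phi_k,\phi_k\rangle}=-\frac9{64}|k|^2+O(|k|^4).$$

The difference $P_k(r)-P_k^\sharp(r)$ has norm at most $C(1+r)^{15}e^{-r}$. By Lemma 5.1, the region $|k|\ge k_0$ contributes $O(e^{-cr})$ to $\Phi$. Taking $k_0$ small, we obtain for $r\ge1$
$$\Phi(r)=-\frac9{64\,(2\pi)^2}\int_{\mathbb R^2}|k|^2e^{-3|k|^2r/8}\,dk+O(r^{-3})=-\frac1{4\pi r^2}+O(r^{-3}).$$
This proves Proposition 3.8. ∎

## 6 Outlook on longer times and higher dimensions

The restriction $t\le\varepsilon^{-\gamma}$ comes from Proposition 3.6, where trajectories with two pathologies are estimated in absolute value. One expects these trajectories to have cancellations of their own, so that they only change the amplitude of the tail by a factor tending to one as $\varepsilon\to0$. A proof would give the decay $t^{-2}$ at fixed $\varepsilon$, and Theorem 2.4 with $t=\infty$. It would require control of pathologies to all orders, which we do not have.

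In dimension three the predicted tail is of order $\varepsilon^2t^{-5/2}$ [EW]. Clusters of three spheres are also met with probability of order $\varepsilon^2$, so one has to show that they rarely reverse the trajectory. Inequality (4.7) holds in every dimension and for every fixed sequence of obstacles. With three obstacles, however, the number of possible sequences grows exponentially in the number of reflections, and the first-moment bound (4.6) no longer suffices.
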